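\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\La}{\Lambda}
\newcommand{\saw}[1]{(\!(#1)\!)}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\Ai}{\operatorname{Ai}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Asymptotic analysis of Young diagrams of maximal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the leading correction to the limit shape of the Young diagrams which index the largest irreducible representations of the symmetric group $S_n$. The main difficulty is that the rows have integer lengths, which causes the boundary to lock onto rational slopes. We prove that the uniform distance to the limit shape is asymptotic to $(\log n)^2/(32\pi^2)$, and that the deviation, divided by $(\log n)^2$, converges pointwise to a multiple of Thomae's function. At the ends of the diagram there is a discrete boundary layer: the $i$th row has length $2\sqrt n+\mathfrak a_in^{1/6}+o(n^{1/6})$, where $\mathfrak a_i$ is the $i$th zero of the Airy function.
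\end{abstract}

\maketitle

\noindent\textbf{Keywords}: symmetric group, maximal dimension, limit shape, discrete log-gas, boundary layer.

\noindent\textbf{MSC}: 05E10, 20C30, 41A60, 82B20.

\section{Introduction}

Many extremal problems in combinatorics amount to finding the ground state of a system of interacting particles. A classical example is the problem of identifying the largest irreducible representation of the symmetric group $S_n$, or equivalently the Young diagram with $n$ boxes which has the most standard tableaux. By the hook length formula, the rows of a diagram behave like charges on $\Z$ with logarithmic repulsion. The problem goes back to \cite{BMSW54}, and has been the subject of repeated computations \cite{McK76,VP10}; see \cite{PPY19} for its history and its role in the study of Kronecker and Littlewood--Richardson coefficients.

The problem has two parts: the size of the largest dimension, and the shape of the diagrams which attain it. Vershik and Kerov \cite{VK85} showed that the largest dimension is $\sqrt{n!}\,e^{-\Theta(\sqrt n)}$, and Aggarwal and Elboim \cite{AE26} recently proved that the coefficient of $\sqrt n$ converges. As for the shape, maximal diagrams are known to approach the Logan--Shepp--Vershik--Kerov curve after rescaling by $\sqrt n$ \cite{LS77,VK85}. The variational argument behind this result applies to all diagrams whose dimension is within a factor $e^{O(\sqrt n)}$ of the maximum, and it locates the boundary only up to a power of $n$. To the best of our knowledge, neither the true size of the error nor the second term in the length of the first row has been found. Here we determine both.

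\subsection{Setting}
A partition $\lambda$ of $n$ indexes an irreducible representation of dimension $n!/H(\lambda)$, where $H(\lambda)$ is the product of its hook lengths. We call $\lambda$ \emph{maximal} if it minimises $H$ among partitions of $n$.

The box in row $i$ and column $j$ has content $j-i$. Let $w_k$ be the number of boxes of content $k$, so that $w_0$ is the side of the Durfee square, and extend $w$ to $\R$ by linear interpolation. The \emph{profile} and the \emph{height function} of $\lambda$ are
\[
 \omega_\lambda(t):=|t|+2w(t),\qquad h(t):=\tfrac12\big(\omega_\lambda(t)-t\big).
\]
The graph of $\omega_\lambda$ is the boundary of the rotated diagram. The function $\eta:=-h'$ equals $1$ on the cells $[\lambda_i-i,\lambda_i-i+1]$, $i\ge1$, which we call \emph{occupied}. It equals $0$ on all other cells $[k,k+1]$, which we call \emph{empty}. The limit shape is $\Omega_{2\sqrt n}$, where
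\[
 \Omega_R(t):=\frac2\pi\Big(t\arcsin\frac tR+\sqrt{R^2-t^2}\Big)\quad\text{for }|t|\le R,
 \qquad \Omega_R(t):=|t|\quad\text{otherwise}.
\]
The corresponding density of occupied cells is $\rho:=(1-\Omega_R')/2$. It satisfies $\rho(R\cos\pi\alpha)=\alpha$ for $\alpha\in[0,1]$.

\subsection{Main results}
Let $q(\alpha,\delta)\ge2$ be the least denominator of a rational number in $[\alpha-\delta,\alpha+\delta]\setminus\Z$. In Theorem~\ref{thm:bulk} we prove that, uniformly over $\alpha\in[0,1]$ and maximal partitions $\lambda$ of $n$,
\begin{equation}\label{main}
 \big(\omega_\lambda-\Omega_{2\sqrt n}\big)\big(2\sqrt n\cos\pi\alpha\big)
 =\frac2{\pi^2}\int_{n^{-1/4}}^1\frac{\log(1/\delta)}{q(\alpha,\delta)}\,\frac{d\delta}\delta+O\big(\log^{3/2}n\big).
\end{equation}
The integral is largest at $\alpha=1/2$, where it equals $(\log n)^2/64$. This gives the exact rate of convergence to the limit shape, and a correction to the Durfee square:
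\begin{equation}\label{sup}
 \big\|\omega_\lambda-\Omega_{2\sqrt n}\big\|_\infty=\frac{\log^2n}{32\pi^2}+O\big(\log^{3/2}n\big),\qquad
 w_0=\frac2\pi\sqrt n+\frac{\log^2n}{64\pi^2}+O\big(\log^{3/2}n\big).
\end{equation}
For fixed $\alpha\in(0,1)$ we obtain
\begin{equation}\label{thomae}
 \lim_{n\to\infty}\frac{(\omega_\lambda-\Omega_{2\sqrt n})(2\sqrt n\cos\pi\alpha)}{\log^2n}
 =\begin{cases}\dfrac1{16\pi^2q}&\text{if }\alpha=p/q\text{ in lowest terms},\\[2mm]0&\text{if }\alpha\text{ is irrational}.\end{cases}
\end{equation}

Near $\pm2\sqrt n$ the boundary is almost parallel to the rows or columns, and \eqref{main} does not resolve their individual lengths. Let $0>\mathfrak a_1>\mathfrak a_2>\cdots$ be the zeros of $\Ai$, so that $\mathfrak a_1=-2.338\ldots$. In Theorem~\ref{thm:edge} we prove that, for each fixed $i$,
\begin{equation}\label{airy}
 \lambda_i=2\sqrt n+\mathfrak a_i\,n^{1/6}+o(n^{1/6}).
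\end{equation}
The same holds for the columns, since the conjugate $\lambda'$ of a maximal partition is maximal.

\subsection{Discussion and conclusion}
We comment on these results and on the origins of the methods.

\emph{Comparison with typical diagrams}. A maximal diagram is a mode of the Plancherel measure. A random diagram drawn from this measure fluctuates on the scale $\sqrt{\log n}$ at a fixed point of the bulk \cite{BS07}. Thus, at points of rational density, the most likely diagram lies much further from the limit shape than a typical one. The scale $n^{1/6}$ in \eqref{airy} is that of the random fluctuations found in \cite{BDJ99,BOO00}.

\emph{The role of integrality}. Lattice gases with convex repulsion are known to lock onto rational densities \cite{Hub78,PU78,BB82}. In our problem the density passes slowly through all of $[0,1]$, and \eqref{main} is the resulting displacement of the boundary. In the boundary layer the particles are far apart and integrality ceases to matter. Accordingly, \eqref{airy} agrees with the behaviour of Stieltjes' continuous equilibrium, the zeros of Hermite polynomials \cite[Chapter VI]{Sze75}.

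\emph{Comparison with \cite{AE26}}. That paper concerns the value of the maximum. Its authors point out that the loop equations normally used to prove rigidity of discrete log-gases are not available in their setting, and they work with specially constructed near-minimisers. Our results concern the exact maximisers. We obtain rigidity from the optimality conditions of a convex relaxation.

\emph{Methods}. The relaxation is the Lov\'asz extension \cite{Lov83}. It expresses energy differences as sums of non-negative first-order Taylor remainders of pair interactions, a decomposition used for repulsive chains in \cite{HHvM16}. The passage from a potential of size $\log n$ to a discrepancy of size at most $\log^2n$ follows the pattern of \cite{Bla92}. Comparing a ground state with its translates is the basic device of Aubry--Mather theory \cite{ALD83}. We make this comparison quantitative, and use it to identify the Lagrange multipliers of the integrality constraints; this is the step which produces \eqref{main}. The function $g+1/g$ in \S\ref{sec:edge} is the combination which appears in Nekrasov's equations \cite{BGG17}. Here its poles do not cancel, and we estimate their residues instead.

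\emph{Limitations}. We do not claim that the error in \eqref{main} is optimal, and we give no rate in \eqref{airy}. The main term $(\log n)^2/(32\pi^2)$ is below $1$ for $n\le10^7$, so it cannot be seen in existing tables.

\smallskip
In \S\ref{sec:equil} we derive the force balance and the a priori estimates. The bulk is treated in \S\ref{sec:bulk}, and the boundary layer in \S\ref{sec:edge}.

\section{Equilibrium equations and a priori estimates}\label{sec:equil}

Throughout, $n$ is large and $\La:=\log n$. The constants $c,C>0$, and those implied by $O(\cdot)$, $\lesssim$ and $\asymp$, are absolute. We write $\|t\|$ for the distance from $t$ to $\Z$, $\saw t:=t-\lfloor t\rfloor-\frac12$, and $\av fI$ for the average of $f$ over $I$.

In this section we first replace the constraint on the number of boxes by a chemical potential. We then estimate the minimisers of the resulting energy, and show in \S\ref{ssec:constraint} that every maximal partition is close to one of them.

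\subsection{Reformulation}
For $r\in\Z$, put $\ell(r):=\log|r|$ if $r\ne0$ and $\ell(0):=-\log4$. For $r\neq0$, let
\[
 J(r):=2\ell(r)-\ell(r+1)-\ell(r-1).
\]
Then $J(r)>0$ and $J(r)=r^{-2}+O(r^{-4})$. We abbreviate $J_{kl}:=J(l-k)$. The following is a discrete form of the identity of Vershik and Kerov \cite{VK85}.

\begin{lem}\label{lem:hook}
For every partition, $\log H=\frac12\sum_{k<l}J_{kl}(w_k-w_l)^2+\sum_k\ell(k)w_k$.
\end{lem}

\begin{proof}
In Frobenius coordinates $(a_i\,|\,b_i)$ we have $1/H=\det[1/((a_i+b_j+1)a_i!\,b_j!)]$; see \cite{BOO00}. By Cauchy's determinant,
\[
 \frac1H=\frac{\prod_{i<j}(a_i-a_j)(b_i-b_j)}{\prod_{i,j}(a_i+b_j+1)\prod_ia_i!\,b_i!}.
\]
The sequence $f_k:=w_k-w_{k+1}$ equals $1$ at each $a_i$, $-1$ at each $-b_i-1$, and $0$ elsewhere. Moreover, $\sum f_k^2=2w_0$ and $\log\prod a_i!\,b_i!=\sum_{k\ne0}\ell(k)w_k$. Hence
\[
 \log H=-\tfrac12\sum_{k,l}f_kf_l\,\ell(k-l)+\sum_k\ell(k)w_k.
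\]
Now sum by parts in $k$ and $l$, and use that the second differences of $\ell$ add up to zero.
\end{proof}

Let $e(m)$ be the minimum of $\log H$ over partitions of $m$. The squares of the dimensions add up to $m!$, and there are $e^{O(\sqrt m)}$ partitions, so $e(m)=\frac m2\log m-\frac m2+O(\sqrt m)$. Choose $R>0$ such that $\log(R/2)$ is the slope of a supporting line at $n$ of the lower convex envelope of $e$. Then
\[
 E(\nu):=\log H(\nu)-|\nu|\log(R/2)
\]
has minimisers $\mu^-,\mu^+$ in the set of all partitions with $|\mu^-|\le n\le|\mu^+|$. By the estimate for $e(m)$, the minimisers of $E$ have bounded size when $R$ is bounded, and size $(1+o(1))R^2/4$ as $R\to\infty$. Therefore $R=(2+o(1))\sqrt n$, and every minimiser has at most $2n$ boxes. We set $N:=3n$.

Until the end of \S\ref{sec:bulk}, $R$ has this value, $\mu$ is a minimiser of $E$, and $w,h,\eta$ refer to $\mu$.

\subsection{The force balance}
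Let $P$ be the piecewise linear function which interpolates $t^2/2$ at the integers. Put $P_r:=P$ for $r\ge2$. Let $P_1$ equal $P$ on $[0,1]$ and $+\infty$ elsewhere.

\begin{lem}[Force balance]\label{lem:dual}
There are numbers $s_{kl}=-s_{lk}$, vanishing when $|k|,|l|>N$, such that
\begin{gather}
 h_k-h_l+s_{kl}\in\partial P_{l-k}(h_k-h_l)\quad\text{for }k<l,\label{subgrad}\\
 \sum_{l\ne k}J_{kl}(w_k-w_l+s_{kl})+\ell(k)-\log(R/2)=0\quad\text{for }|k|\le N.\label{balance}
\end{gather}
\end{lem}

\begin{proof}
Consider the real sequences $v$ supported in $[-N,N]$ for which $v_k+\max(-k,0)$ has all its decrements in $[0,1]$. On this polytope define
\[
 \hat E(v):=\sum_{k<l}J_{kl}P(v_k-v_l)+\sum_k\big(\ell(k)-\log(R/2)\big)v_k.
\]
Let $\theta$ be uniformly distributed in $[0,1)$. The integers $\lfloor v_k+\theta\rfloor$ are the content counts of a partition. Each difference $\lfloor v_k+\theta\rfloor-\lfloor v_l+\theta\rfloor$ takes at most two consecutive values and has mean $v_k-v_l$. By Lemma~\ref{lem:hook}, $\hat E(v)$ is the mean energy of this random partition, and so $w$ minimises $\hat E$.

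After collecting, for each $k$, the terms with $|l|>N$, the function $\hat E$ together with its constraints is a finite sum of polyhedral convex functions. The sum rule for subdifferentials \cite[Theorem 23.8]{Roc70} gives \eqref{balance}. It also gives \eqref{subgrad}, because $\partial P(t+m)=\partial P(t)+m$ for $m\in\Z$.
\end{proof}

Condition \eqref{subgrad} says that $|s_{kl}|\le\frac12$ for $l-k\ge2$, that $s_{k,k+1}\ge-\frac12$ on occupied cells, and that $s_{k,k+1}\le\frac12$ on empty cells. For $k<l$ and $m:=h_k-h_l$, we define the Taylor remainder
\[
 B_{kl}(t):=P_{l-k}(t)-P(m)-(m+s_{kl})(t-m).
\]
It is convex and non-negative, and it satisfies
\begin{equation}\label{Blower}
 B_{kl}(t)\ge\tfrac12\big(|t-m|-1\big)_+^2,\qquad
 B_{kl}(t)\ge\|t\|\,\big|m+s_{kl}-\lfloor t\rfloor-\tfrac12\big|.
\end{equation}
The first bound is trivial for $l=k+1$, and otherwise follows from $P(t)\ge t^2/2$. The second holds because, where finite, $B_{kl}$ is a non-negative affine function on $[\lfloor t\rfloor,\lfloor t\rfloor+1]$ with slope $\lfloor t\rfloor+\frac12-m-s_{kl}$.

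We need two consequences of \eqref{balance}. First, if $\nu$ has at most $2n$ boxes and height function $h^\nu$, then expanding the square in Lemma~\ref{lem:hook} gives
\begin{equation}\label{splitting}
 E(\nu)-E(\mu)=\sum_{k<l}J_{kl}B_{kl}(h^\nu_k-h^\nu_l).
\end{equation}
Secondly, let $\zeta_l:=h_{l+a}-h_l$ for an integer $a\ge0$. If $k$ and $k+a$ lie in $[-N,N]$, then
\begin{equation}\label{translate}
 \sum_{l\ne k}J_{kl}\big(\zeta_k-\zeta_l+s_{k+a,l+a}-s_{kl}\big)=0.
\end{equation}
To see this, subtract \eqref{balance} at $k$ from \eqref{balance} at $k+a$, and note that the part $\max(-l,0)$ of $h_l$ contributes exactly $\ell(k+a)-\ell(k)$ to \eqref{translate}. For $a=1$ this is the identity $\sum_{r\ge j}J(r)=\ell(j)-\ell(j-1)$, and the general case follows by telescoping.

\subsection{Key estimates}
We measure the deviation from the limit shape by
\[
 u:=\tfrac12(\omega_\mu-\Omega_R),\qquad
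 F(z):=\int\frac{u(t)}{z-t}\,dt,\qquad V(z):=\int u'(t)\log|z-t|\,dt.
\]
Here $u$ is supported in $[-2n,2n]$ and $u'=\rho-\eta$, so $|u'|\le1$. In the upper half-plane $\Re F=V$, and the boundary value of $F$ is $V-i\pi u$. With $w^*(t):=(\Omega_R(t)-|t|)/2$, let
\[
 W(t):=\int (w^*)'(y)\log|t-y|\,dy+t\log(2|t|/R)-t.
\]
This function is odd, and $W'(t)+\log(R/2)$ is the integral of $\log|t-y|$ against the arcsine law on $[-R,R]$. Hence $W=0$ on $[-R,R]$, and $W'(t)=\operatorname{arccosh}(|t|/R)$ elsewhere. Finally, the \emph{stress} across $x\in\Z+\frac12$ is
\[
 S(x):=\sum_{k<x<l}J_{kl}s_{kl}.
\]

\begin{lem}\label{lem:stress}
There is $c_0\in\R$ such that, for all $x\in\Z+\frac12$ with $|x|<N$,
\[
 \int_{x-1/2}^{x+1/2}(V+W)\,dt=c_0-S(x)+O(1).
\]
\end{lem}

\begin{proof}
Define $\gamma$ on $\Z+\frac12$ by $\gamma(\frac12)=0$ and $\gamma(k+\frac12)-\gamma(k-\frac12)=\ell(k)$. Stirling's formula gives $\gamma(x)=x\log|x|-x+O(1)$. Put
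\[
 U(x):=\sum_j(w_{j+1}-w_j)\,\ell(x-j-\tfrac12)+\gamma(x)-x\log(R/2).
\]
The increment of $U+S$ from $k-\frac12$ to $k+\frac12$ is the left-hand side of \eqref{balance}, so $U+S$ is constant. On the other hand,
\[
 (V+W)(t)=\int w'(y)\log|t-y|\,dy+t\log(2|t|/R)-t.
\]
The integral of $\log|t-y|$ over two cells at distance $r$ is $\ell(r)+O((1+r^2)^{-1})$. Since $|w'|\le1$, the integral in the statement equals $U(x)+O(1)$.
\end{proof}

\begin{lem}[A priori bounds]\label{lem:apriori}
The following estimates hold.
\begin{enumerate}
\item[(i)] $|V|\lesssim\La$ on $\mathbb C$, and $|s_{k,k+1}|\lesssim\La+|W(k)|$ for $|k|<N$.
\item[(ii)] $\av{|u-\av uI|^2}I\lesssim\La^2$ for every interval $I$, and $|u|\lesssim\La^2$.
\item[(iii)] $|W|\lesssim\La$ on the support of $w$, the support of $u$ lies in $[-2R,2R]$, and $0\le u(t)\lesssim\La$ for $|t|\ge R$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The pairs with $l-k\ge2$ contribute $O(\La)$ to $S(x)$. Also, $V$ and $W$ oscillate by $O(\La)$ on each cell in $[-N,N]$. By Lemma~\ref{lem:stress} and the sign conditions on $s_{k,k+1}$, we have $V+W\le c_0+C\La$ on the occupied cells in $[-N,N]$, and $V+W\ge c_0-C\La$ on the empty ones.

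The function $V$ is continuous on the Riemann sphere, vanishes at infinity, and is subharmonic off the support of $(\eta-\rho)_+$. It therefore attains its maximum on that support, which lies in occupied cells and in $[-R,2n]$. Since $W\ge0$ there, $0\le\max V\le c_0+C\La$. In the same way $0\ge\min V\ge c_0-C\La$. Thus $c_0$ and $V$ are $O(\La)$, and Lemma~\ref{lem:stress} now bounds $s_{k,k+1}$.

(ii) The function $-\pi u$ is the Hilbert transform of $V$. This transform maps $L^\infty$ boundedly into BMO \cite[Chapter VI]{Gar07}, which is the first claim. We record two standard consequences. For intervals $I\subset I'$,
\begin{equation}\label{bmo}
 |\av uI-\av u{I'}|\lesssim\La\log(2|I'|/|I|),
\end{equation}
and the Poisson integral of $u$ at $t+iy$ is $\av u{[t-y,t+y]}+O(\La)$. Taking $|I|=1$ and $|I'|=n^3$ in \eqref{bmo} gives $|u|\lesssim\La^2$.

(iii) By conjugation it suffices to consider $t\ge0$. The cell $[\mu_1-1,\mu_1]$ is occupied, so $W(\mu_1)\lesssim\La$ by the proof of (i). Hence $\mu_1\le R+Cd_0$, where $d_0:=R^{1/3}\La^{2/3}$. At $z=R+id_0$ we have
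\[
 \int(\eta-\rho)(t)\frac{d_0}{|z-t|^2}\,dt=\Im F'(z)=O(\La/d_0),
\]
because $|\Re F|\lesssim\La$. As $\rho(t)\lesssim\sqrt{|R-t|/R}$, it follows that
\[
 u(R)=\int_R^\infty\eta\lesssim\La+d_0\sqrt{d_0/R}\lesssim\La.
\]
Finally, $u$ is non-negative and non-increasing on $[R,\infty)$.
\end{proof}

The next lemma recovers local averages of $u$ from the values of $V$ inside $[-R,R]$.

\begin{lem}\label{lem:hilbert}
Let $d:=R-|t_0|$. If $0<y\le d$, then
\[
 \av u{[t_0-y,t_0+y]}=-\frac1{\pi^2}\int_{y<|t-t_0|<d}\frac{V(t)}{t_0-t}\,dt+O(\La).
\]
If $d\le R^{1/3}\La^{20}$, then $|u(t_0)|\lesssim\La\log\La$.
\end{lem}

\begin{proof}
We may assume $t_0\ge0$. The function $f(z):=F(z)/\sqrt{z^2-R^2}$ is $O(|z|^{-2})$ at infinity and has integrable singularities at $\pm R$. Hence $f(z)=\frac1\pi\int\Im f(t)\,(t-z)^{-1}dt$ in the upper half-plane. By Lemma~\ref{lem:apriori}(i) and (iii), $|\Im f(t)|\lesssim\La|t^2-R^2|^{-1/2}$ on $\R$. For $z=t_0+id$ this gives $|f(z)|\lesssim\La(Rd)^{-1/2}$, and so $|F(t_0+id)|\lesssim\La$. Next,
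\[
 \Im F(t_0+iy)-\Im F(t_0+id)=\frac1\pi\int V(t_0-s)\Big[\frac s{s^2+y^2}-\frac s{s^2+d^2}\Big]ds.
\]
The bracket differs from $s^{-1}\mathbf 1_{y<|s|<d}$ by $O(1)$ in $L^1$. Since $-\Im F/\pi$ is the Poisson integral of $u$, the first claim follows.

For the second, we may assume $d>0$ by Lemma~\ref{lem:apriori}(iii). Let $y:=R^{1/3}\La^{-10}$. The integral of $\rho$ over $[t_0-y,t_0+y]$ is $O(1)$, and $u'\le\rho$. Therefore
\[
 \av u{[t_0,t_0+y]}-C\le u(t_0)\le\av u{[t_0-y,t_0]}+C.
\]
By \eqref{bmo}, both averages are within $O(\La\log\La)$ of $\av u{[R,R+y]}=O(\La)$.
\end{proof}

\subsection{Restoring the size constraint}\label{ssec:constraint}
We use the following Sobolev-type inequality here and again in \S\ref{sec:bulk}.

\begin{lem}\label{lem:chain}
Let $I$ be a set of at most $7n$ consecutive integers, and suppose that $Z:I\to\R$ satisfies $\sum_{k<l\in I}J_{kl}(|Z_k-Z_l|-1)_+^2\le\Gamma$. Then $|Z_k-\av ZI|\lesssim\La+\sqrt{\Gamma\La}$ for all $k\in I$.
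\end{lem}

\begin{proof}
By repeated bisection choose intervals $I=I^0\supset\dots\supset I^m=\{k\}$ with $m\lesssim\La$. Let $\Gamma_j$ be the part of the sum which comes from pairs with one point in $I^{j+1}$ and the other in $I^j\setminus I^{j+1}$. There are at least $c|I^j|^2$ such pairs, each with $J_{kl}\gtrsim|I^j|^{-2}$. Hence $|\av Z{I^{j+1}}-\av Z{I^j}|\le1+C\sqrt{\Gamma_j}$. Since $\sum_j\Gamma_j\le\Gamma$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lem}\label{lem:constraint}
We have $R=2\sqrt n+O(\La)$, and $\|\omega_\lambda-\omega_{\mu^-}\|_\infty\lesssim\La$ for every maximal partition $\lambda$ of $n$.
\end{lem}

\begin{proof}
For any minimiser $\mu$, the function $F$ is holomorphic for $|z|>2R$, with $|\Re F|\lesssim\La$ and $F(z)=(|\mu|-R^2/4)/z+O(|z|^{-2})$. Thus $|\mu|=R^2/4+O(R\La)$. Applying this to $\mu^\pm$ proves the first claim.

Now take $\mu=\mu^-$. We construct a partition $\nu$ of $n$ with $E(\nu)\le E(\mu)+C\La$; we may assume $|\mu|<n$. All terms in \eqref{splitting} vanish for $\mu^+$. By \eqref{Blower}, any two values of $\zeta:=h^{\mu^+}-h$ differ by at most $1$. As $\zeta$ has finite support and positive sum, it takes values in $\{0,1\}$. So $\mu\subset\mu^+$, and the rows of $\mu^+/\mu$ occupy disjoint intervals of contents, in decreasing order.

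Add the boxes of $\mu^+/\mu$ to $\mu$ row by row from the top, and from left to right, until a partition $\nu$ of $n$ is reached. At most three cuts divide $\Z$ into intervals on each of which $h^\nu$ coincides with $h$ or with $h^{\mu^+}$. In \eqref{splitting}, only pairs which straddle a cut and meet the support of $\zeta$ contribute. Those with $l-k\ge2$ have $B_{kl}\le1$ and total weight $O(\La)$. There are at most three with $l=k+1$. Each of these contributes $O(\La)$, by Lemma~\ref{lem:apriori}(i) for $\mu$ and Lemma~\ref{lem:apriori}(iii) for $\mu^+$.

Thus $E(\lambda)\le E(\nu)\le E(\mu)+C\La$. By \eqref{splitting} and \eqref{Blower}, Lemma~\ref{lem:chain} applies to $Z=h^\lambda-h$ on $[-N,N]$ with $\Gamma\lesssim\La$. The average of $Z$ is $O(1)$, so $|Z|\lesssim\La$.
\end{proof}

\section{Asymptotic analysis in the bulk}\label{sec:bulk}

Lemmas~\ref{lem:stress} and~\ref{lem:hilbert} express $u$ through the multipliers $s_{kl}$. We now show that, for most pairs, $s_{kl}$ is determined by a local average of the height function. This allows us to compute the contribution to $u$ of each dyadic scale.

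\subsection{Notation and preliminaries}
Fix an integer $k_0$ with $d:=R-|k_0|\ge R^{1/3}\La^{20}$, and put $R_0:=\sqrt{Rd}$. Then $d\ge\La^{15}\sqrt{R_0}$. From the formula for $\rho$,
\begin{equation}\label{rho}
 -\rho'(t)\asymp\frac1{R_0}\quad\text{for }|t-k_0|\le\frac d2,\qquad
 |\rho(t)-\rho(k_0)|\lesssim\frac{|t-k_0|}{R_0}\quad\text{for all }t.
\end{equation}
Given integers $1\le L\le K\le d/20$, we write
\[
 I_j:=\Z\cap[k_0-jK,k_0+jK],\qquad \bar h_k:=\frac1L\sum_{a=0}^{L-1}h_{k+a},\qquad
 t_{kl}:=\bar h_k-\bar h_l,\qquad Z:=\bar h-h.
\]
With $\bar u$ defined in the same way as $\bar h$, \eqref{rho} gives
\begin{equation}\label{Z}
 Z_k=\bar u_k-u(k)-\tfrac12(L-1)\rho(k_0)+O(LK/R_0)\quad\text{for }k\in I_3.
\end{equation}

\subsection{Comparison with translates}

\begin{lem}\label{lem:cacc}
We have $\sum_{k<l\in I_3}J_{kl}B_{kl}(t_{kl})\lesssim\La^2(1+LK/R_0)^2$.
\end{lem}

\begin{proof}
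By convexity of $B_{kl}$, it suffices to prove the bound with $h_{k+a}-h_{l+a}$ in place of $t_{kl}$, for each $0\le a<L$. Put $A:=LK/R_0$ and
\[
 \zeta_k:=h_{k+a}-h_k+a\rho(k_0),\qquad g_{kl}:=\zeta_k-\zeta_l+s_{k+a,l+a}-s_{kl}.
\]
By Lemma~\ref{lem:apriori}(ii) and \eqref{rho},
\begin{equation}\label{zeta}
 \av{\zeta^2}{I_j}^{1/2}\lesssim\La+\min(jA,L)\quad\text{for }j\ge1.
\end{equation}
The subgradient inequality \eqref{subgrad} for the pair $(k+a,l+a)$ gives
\begin{equation}\label{monotone}
 g_{kl}(\zeta_k-\zeta_l)\ge B_{kl}(h_{k+a}-h_{l+a})\ge0.
\end{equation}

Let $0\le\chi\le1$ be a cut-off which equals $1$ on $I_3$, vanishes outside $I_4$, and satisfies $|\chi'|\lesssim K^{-1}$ and $|\chi''|\lesssim K^{-2}$. Multiply \eqref{translate} by $\chi_k\zeta_k$ and sum over $k$. Symmetrising the pairs in $I_5$, we obtain
\begin{align*}
 \sum_{k<l\in I_5}J_{kl}\frac{\chi_k+\chi_l}2g_{kl}(\zeta_k-\zeta_l)
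 ={}&-\frac12\sum_{k\in I_5}\zeta_k^2\sum_{l\in I_5\setminus\{k\}}J_{kl}(\chi_k-\chi_l)\\
 &-\sum_{k<l\in I_5}J_{kl}(s_{k+a,l+a}-s_{kl})\frac{\zeta_k+\zeta_l}2(\chi_k-\chi_l)\\
 &-\sum_{k\in I_4}\sum_{l\notin I_5}J_{kl}\,g_{kl}\chi_k\zeta_k.
\end{align*}
In the first term on the right, the inner sum is $O(1/K)$, as one sees by pairing $l=k\pm r$. This term is therefore $O((\La+A)^2)$. In the second, the multipliers are $O(\La)$ for nearest neighbours and $O(1)$ otherwise, so it is $O(\La\av{|\zeta|}{I_5})=O(\La(\La+A))$. For the third, a dyadic decomposition and \eqref{zeta} give
\[
 \sum_{l\notin I_5}J_{kl}|g_{kl}|\lesssim\frac{|\zeta_k|+\La+A\La}K\quad\text{for }k\in I_4.
\]
Thus all three terms are $O(\La^2(1+A)^2)$, and \eqref{monotone} gives the result.
\end{proof}

As a first application, we show that scales below $\sqrt{R_0}$ contribute only to the error in \eqref{main}.

\begin{lem}[Small scales]\label{lem:small}
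For $K=\lceil\sqrt{R_0}\rceil$ we have $u(k_0)=\av u{[k_0-K,k_0+K]}+O(\La^{3/2})$.
\end{lem}

\begin{proof}
Take $L=K$. By Lemma~\ref{lem:cacc} and \eqref{Blower}, Lemma~\ref{lem:chain} applies to $Z$ on $I_3$ with $\Gamma\lesssim\La^2$. Using \eqref{Z}, we obtain
\[
 u(k_0)=\bar u_{k_0}-\av{\bar u}{I_3}+\av u{I_3}+O(\La^{3/2}).
\]
By \eqref{bmo}, each of the three averages is $\av u{[k_0-K,k_0+K]}+O(\La)$.
\end{proof}

\subsection{The stress on a dyadic scale}
For $0<\delta<1$, define
\[
 \Phi_\delta(\alpha):=\sum_{1\le r\le1/\delta}\frac{\saw{r\alpha}}r.
\]

\begin{lem}[Large scales]\label{lem:dyadic}
Let $\La^{11}\sqrt{R_0}\le K\le d/20$ and $\delta:=K/R_0$. Let $\psi(t):=1/(k_0-t)$ for $K<|t-k_0|\le2K$, and $\psi(t):=0$ otherwise. Then
\[
 \int\psi V\,dt=\sum_{k\in\Z}\psi(k)\,\Phi_\delta(\rho(k))+O(\log\La).
\]
\end{lem}

\begin{proof}
We choose
\[
 L:=\lceil\La^7/\delta\rceil,\qquad b:=\lceil\La^4/\delta\rceil,\qquad r_*:=\lfloor K\La^{-17}\rfloor,\qquad
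 \varepsilon_r:=\min(r,b)\,\delta\La^{-5}.
\]
Since $\delta\le1/20$ and $K\delta\ge\La^{22}$, we have $b\le L\le K$, $b\le r_*$ and $\varepsilon_b\asymp1/\La$.

\emph{Step 1: reduction to the multipliers.} The function $\psi$ is odd about $k_0$, and its supremum and total variation are $O(1/K)$. By Lemma~\ref{lem:stress} and Lemma~\ref{lem:apriori}(i),
\[
 \int\psi V=-\sum_{r\ge1}J(r)\sum_k\Psi_r(k)\,s_{k,k+r}+O(1),\qquad
 \Psi_r(k):=\sum_{j=0}^{r-1}\psi(k+j+\tfrac12).
\]
We have $\sum_k|\Psi_r(k)|\lesssim\min(r,K)$, so the terms with $r>r_*$ contribute $O(\log\La)$. For the others we use $\sum_k|\Psi_r(k)-r\psi(k)|\lesssim r^2/K$. This gives
\begin{equation}\label{step1}
 \int\psi V=-\sum_{r\le r_*}rJ(r)\sum_k\psi(k)\,s_{k,k+r}+O(\log\La).
\end{equation}
All the pairs which occur here lie in $I_3$.

\emph{Step 2: identification of the multipliers.} Since $|u|\lesssim\La^2$, for $k\in I_4$ we have
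\[
 t_{k,k+1}=\frac{h_k-h_{k+L}}L=\rho(k)+O\Big(\frac{\La^2}L+\frac L{R_0}\Big)=\rho(k)+O(\delta\La^{-5}).
\]
Consequently,
\begin{equation}\label{slope}
 t_{k,k+r}=r\rho(k)+O(\varepsilon_r)\quad\text{for }k\in I_3,\ r\le b.
\end{equation}
We decompose
\[
 s_{kl}=-\saw{t_{kl}}+(Z_k-Z_l)+e_{kl},\qquad e_{kl}:=h_k-h_l+s_{kl}-\lfloor t_{kl}\rfloor-\tfrac12.
\]
By \eqref{Z}, $Z$ oscillates by $O(\La^7)$ on $I_3$. After summation by parts, the terms $Z_k-Z_l$ therefore contribute $O(r_*\La^7/K)=O(1)$ to \eqref{step1}.

Let $r=l-k$. If $\|t_{kl}\|\ge\varepsilon_r$, then $|e_{kl}|\le B_{kl}(t_{kl})/\varepsilon_r$ by \eqref{Blower}. This is always the case for $r=1$, by \eqref{slope} and the bound $\min(\rho,1-\rho)\gtrsim\delta$ on $I_3$. For $r\ge2$ we also have $|e_{kl}|\le1+|Z_k-Z_l|\lesssim1+B_{kl}(t_{kl})$. In all cases,
\[
 |e_{kl}|\lesssim B_{kl}(t_{kl})/\varepsilon_r+\mathbf 1\{\|t_{kl}\|<\varepsilon_r\}.
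\]
For $r\le r_*$ we have $r/(K\varepsilon_r)\lesssim\La^{-16}$, while the sum in Lemma~\ref{lem:cacc} is $O(\La^{16})$. So the terms $B_{kl}/\varepsilon_r$ contribute $O(1)$ to \eqref{step1}. Replacing $rJ(r)$ by $1/r$, we arrive at
\begin{equation}\label{step2}
 \int\psi V=\sum_{r\le r_*}\frac1r\sum_k\psi(k)\Big[\saw{t_{k,k+r}}+O\big(\mathbf 1\{\|t_{k,k+r}\|<\varepsilon_r\}\big)\Big]+O(\log\La).
\end{equation}

\emph{Step 3: the range $r\le b$.} For $m\ge1$, the sequence $m\rho(k)$ is monotone on $I_3$, with steps of size $\asymp m\delta/K$. Hence
\begin{equation}\label{count}
 \#\{k\in I_3:\|m\rho(k)\|\le m\delta\xi\}\lesssim(1+m\delta)\,\xi K\quad\text{for }1/K\le\xi\le1.
\end{equation}
Apply this with $m=r$ and $\xi=C\La^{-5}$, and use \eqref{slope}. For all but $O(K/\La)$ values of $k$, we find that $\|t_{k,k+r}\|\ge\varepsilon_r$ and $\saw{t_{k,k+r}}=\saw{r\rho(k)}+O(1/\La)$. The part of \eqref{step2} with $r\le1/\delta$ is therefore $\sum_k\psi(k)\Phi_\delta(\rho(k))+O(1)$. The part with $1/\delta<r\le b$ is $O(\log\La)$.

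\emph{Step 4: the range $b<r\le r_*$.} Divide this range into blocks $[r_0,r_0+b)$. At a total cost $O(1)$, we discard an incomplete last block and replace $1/r$ by $1/r_0$ on each of the others. Fix $k\in I_2$ and a block, and let $l:=k+r_0$. By \eqref{slope},
\[
 t_{k,l+j}=t_{kl}+j\rho(l)+O(1/\La)\quad\text{for }0\le j<b.
\]
Apply the Erd\H os--Tur\'an inequality \cite[Chapter 2]{KN74} to the numbers $j\rho(l)$. It follows that the discrepancy modulo $1$ of the $b$ numbers $t_{k,l+j}$ is $O(\mathcal D(l))$, where
\[
 \mathcal D(l):=\frac1\La+\sum_{1\le m\le\La}\frac1m\min\Big(1,\frac1{b\|m\rho(l)\|}\Big).
\]
The average of the bracket in \eqref{step2} over the block is then also $O(\mathcal D(l))$. By \eqref{count} with $\xi=\La^{-2}$, the $m$th term of $\mathcal D$ has average $O(\La^{-2})$ over $I_3$, so $\av{\mathcal D}{I_3}\lesssim1/\La$. The block thus contributes $O(b/(r_0\La))$, and all blocks together contribute $O(1)$.
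\end{proof}

\begin{lem}\label{lem:farey}
Let $\beta-\alpha\asymp\delta$, and let $q$ be the least denominator of a fraction in $(\alpha,\beta]$. Then
\[
 \Phi_\delta(\beta)-\Phi_\delta(\alpha)=-\frac{\log(1/\delta)}q+O(1).
\]
\end{lem}

\begin{proof}
We have $\saw{r\beta}-\saw{r\alpha}=r(\beta-\alpha)-\#\{i\in\Z:\alpha<i/r\le\beta\}$. Collecting equal fractions, we obtain
\[
 \Phi_\delta(\beta)-\Phi_\delta(\alpha)=O(1)-\sum_{p/m}\frac1m\Big(\log\frac1{m\delta}+O(1)\Big),
\]
where the sum runs over the reduced fractions in $(\alpha,\beta]$ with $m\le1/\delta$. If there are none, then $q>1/\delta$ and the claim holds. Otherwise, one fraction with denominator $q$ gives the main term.

Distinct fractions with denominators $m,m'$ are at least $1/(mm')$ apart. Hence all the remaining fractions have $m\gtrsim\delta^{-1/2}$, and $O(Q^2\delta)$ of them have $Q\le m<2Q$. Their contribution is bounded by a constant times the sum of $Q\delta(1+\log(1/(Q\delta)))$ over dyadic $Q\le1/\delta$, which is $O(1)$.
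\end{proof}

\subsection{Main result: the correction to the limit shape}

\begin{thm}\label{thm:bulk}
Formula \eqref{main} holds uniformly over $\alpha\in[0,1]$ and maximal partitions $\lambda$ of $n$. In particular, \eqref{sup} and \eqref{thomae} hold.
\end{thm}

\begin{proof}
Take $\mu=\mu^-$, let $k_0$ be an integer nearest to $R\cos\pi\alpha$, and put $d:=R-|k_0|$. Profiles are $1$-Lipschitz and $|\partial_R\Omega_R|\le1$. By Lemma~\ref{lem:constraint}, the left-hand side of \eqref{main} is therefore $2u(k_0)+O(\La)$. We will use the bound
\begin{equation}\label{qbound}
 1/q(\alpha,\delta)\le\|\alpha\|+\delta,
\end{equation}
which holds because a non-integer fraction with denominator $q$ is at least $1/q$ away from $\Z$.

If $d<R^{1/3}\La^{20}$, then $\|\alpha\|\lesssim R^{-1/3}\La^{10}$, and the integral in \eqref{main} is $O(1)$ by \eqref{qbound}. In this case \eqref{main} follows from the second part of Lemma~\ref{lem:hilbert}.

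Otherwise, $\|\alpha\|\asymp d/R_0=R_0/R$ and $|\rho(k_0)-\alpha|\lesssim1/R_0$. Let $K_1:=\lceil\La^{11}\sqrt{R_0}\rceil$, and let $K_2\in(d/20,d/10]$ be $K_1$ times a power of $2$. Lemmas~\ref{lem:hilbert} and~\ref{lem:small}, together with $|V|\lesssim\La$, give
\[
 u(k_0)=-\frac1{\pi^2}\int_{K_1<|t-k_0|\le K_2}\frac{V(t)}{k_0-t}\,dt+O(\La^{3/2}).
\]
Apply Lemma~\ref{lem:dyadic} on each of the $O(\La)$ dyadic scales. Then pair $k_0-j$ with $k_0+j$ and apply Lemma~\ref{lem:farey}. This yields
\[
 u(k_0)=\frac1{\pi^2}\sum_{K_1<j\le K_2}\frac{\log(R_0/j)}{j\,q_j}+O(\La^{3/2}),
\]
where $q_j$ is the least denominator in $(\rho(k_0+j),\rho(k_0-j)]\subset(0,1)$. By \eqref{rho},
\[
 q(\alpha,Cj/R_0)\le q_j\le q(\alpha,cj/R_0).
\]
Since $q(\alpha,\cdot)$ is monotone, the sum equals the integral in \eqref{main} restricted to $[K_1/R_0,K_2/R_0]$, up to $O(\La)$.

It remains to adjust the limits. Lowering $K_1/R_0$ to $R_0^{-1/2}$ costs $O(\La\log\La)$. The ratio of $R_0^{-1/2}$ to $n^{-1/4}$ is $\asymp\|\alpha\|^{-1/2}$, so by \eqref{qbound} moving on to $n^{-1/4}$ costs $O(\La\|\alpha\|\log(1/\|\alpha\|))=O(\La)$. Raising $K_2/R_0\asymp\|\alpha\|$ to $1$ costs $O(1)$, again by \eqref{qbound}. This proves \eqref{main}.

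For $|t|\ge2\sqrt n$, the difference $\omega_\lambda(t)-|t|$ lies between $0$ and its value at the nearer endpoint. Since $q(\alpha,\delta)\ge2=q(\frac12,\delta)$, we obtain \eqref{sup}. Finally, as $\delta\to0$, the number $q(\alpha,\delta)$ is eventually $q$ if $\alpha=p/q\in(0,1)$, and tends to infinity if $\alpha$ is irrational. This gives \eqref{thomae}.
\end{proof}

\section{Asymptotic analysis in the boundary layer}\label{sec:edge}

Lemma~\ref{lem:constraint} is too coarse to locate individual rows, so we now work directly with a maximal partition $\lambda$. We use its stability under moving a single box to derive an approximate Riccati equation, in which the remaining constant is fixed by matching with the bulk. In this section $R:=2\sqrt n$, the function $\eta$ refers to $\lambda$, and
\[
 D:=n^{1/6}\La^6,\qquad\varrho:=n^{-1/6}\La^3\asymp\sqrt{D/R}.
\]

\subsection{Reformulation}
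Let $x$ run over the contents of the boxes which can be added to $\lambda$, and $y$ over the contents of those which can be removed. We call these integers \emph{corners}. Each $x$ is the right endpoint of an occupied cell, and each $y$ is the left endpoint of one. Kerov's formulae for the transition and co-transition measures \cite{Ker00} state that
\begin{equation}\label{kerov}
 G(z):=\frac{\prod_y(z-y)}{\prod_x(z-x)}=\sum_x\frac{p_x}{z-x},\qquad\frac1{G(z)}=z-\sum_y\frac{c_y}{z-y},
\end{equation}
where $p_x=H(\lambda)/H(\lambda+x)$, $c_y=H(\lambda)/H(\lambda-y)$, $\sum p_x=1$ and $\sum c_y=n$. Removing the box $y$ multiplies $G$ by $1-(z-y)^{-2}$. Since $\lambda$ is maximal, it follows that
\begin{equation}\label{exchange}
 p_xc_y\big(1-(x-y)^{-2}\big)=\frac{H(\lambda)}{H(\lambda-y+x)}\le1\quad\text{for }|x-y|\ge2.
\end{equation}

By Theorem~\ref{thm:bulk} there are corners of both kinds in $[R/2,\infty)$. Let $p^*$ and $c^*$ be the largest values of $p_x$ and $c_y$ among them. Put $\kappa:=p^*c^*$, and let $\kappa'$ be the same quantity for $\lambda'$. Applying \eqref{exchange} twice gives
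\begin{equation}\label{kappa}
 \kappa\kappa'\le1+C/n.
\end{equation}
We normalise by setting
\[
 \tau:=\sqrt{c^*/p^*},\qquad\sigma:=\log(\tau/\sqrt n),\qquad g:=\tau G,\qquad\tilde p_x:=\tau p_x,\qquad\tilde c_y:=c_y/\tau.
\]
Thus $\tilde p_x,\tilde c_y\le\sqrt\kappa$ at all corners in $[R/2,\infty)$.

For $v:=\Im z>0$ we have $\log G(z)=-\frac12\int\log(z-t)\,\omega_\lambda''(dt)$. Let $m:=\log\tau+\log G$. Integrating by parts twice and using Theorem~\ref{thm:bulk}, we obtain the matching condition
\begin{equation}\label{match}
 m(z)=\sigma+m_0(z)+O(\La^2/v),\qquad m_0(z):=\log\frac{z-\sqrt{z^2-R^2}}R.
\end{equation}
Here $2\cosh m_0=z/\sqrt n$, and $m_0(z)\sim-\sqrt{2(z-R)/R}$ as $(z-R)/R\to0$. With $\mathcal P_z(t):=v/|z-t|^2$, a single integration by parts gives
\begin{equation}\label{theta}
 \theta(z):=-\Im m(z)=\int\eta\,\mathcal P_z\,dt,\qquad-\Im m_0(z)=\int\rho\,\mathcal P_z\,dt.
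\end{equation}

\subsection{Key estimates}

\begin{lem}\label{lem:residues}
Suppose that $\kappa\le1+\varepsilon$, where $0\le\varepsilon\le n^{-1/4}$. Then $|\sigma|\lesssim\varrho$ and
\[
 \sum_{|x-R|\le2D}|1-\tilde p_x|+\sum_{|y-R|\le2D}|1-\tilde c_y|\lesssim(\varepsilon+n^{-1/3})\La^{15}.
\]
Moreover, the hypothesis is satisfied with $\varepsilon=n^{-1/4}$.
\end{lem}

\begin{proof}
Let $\Re z\ge R$ and $n^{1/6}\le v\le2D$. Then $|\Im m_0|\lesssim\sqrt{v/R}$ by \eqref{theta}, and so $\theta\lesssim\varrho$ by \eqref{match}. Taking imaginary parts in \eqref{kerov} gives
\begin{equation}\label{imag}
 e^{\Re m}\sin\theta=\sum_x\tilde p_x\mathcal P_z(x),\qquad
 e^{-\Re m}\sin\theta=\frac v\tau+\sum_y\tilde c_y\mathcal P_z(y).
\end{equation}
On each cell $\mathcal P_z$ varies by a factor $1+O(1/v)$. Hence $\sum_x\mathcal P_z(x)$ and $\sum_y\mathcal P_z(y)$ are at most $\theta(1+C/v)$. Estimating the corners below $R/2$ by means of $\sum p_x=1$ and $\sum c_y=n$, we find
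\begin{equation}\label{twosided}
 e^{\pm\Re m}\sin\theta\le\theta\,(1+\varepsilon+C/v)+Ce^{\pm\sigma}v/R.
\end{equation}
At $z=R+iD$ we have $\theta\asymp\varrho$ and $\Re m=\sigma+O(\varrho)$. Then \eqref{twosided} reads $e^{\pm\sigma}(1-C\varrho)\le1+C\varrho$, so $|\sigma|\lesssim\varrho$.

Next take $z=R+iv$ with $v\in\{D,2D\}$, where now $|m|\lesssim\varrho$. Put $\nu_x:=1-\tilde p_x$ and $\nu_y:=1-\tilde c_y$ at the corners. At any other integer $k$, put $\nu_k:=2$ if both adjacent cells are occupied, and $\nu_k:=0$ if both are empty. The left-hand sides in \eqref{imag} add up to $2\theta+O(\varrho^3)$. The trapezoidal rule evaluates $2\theta$ from \eqref{theta} with error $O(\theta/v^2)=O(\varrho^3)$. Therefore
\[
 \sum_k\frac{\nu_k}{(k-R)^2+v^2}=\frac1\tau+O(\varrho^3/D).
\]
Subtracting the two instances of this identity gives
\[
 \sum_k\nu_kQ_k=O(\varrho^3D),\qquad Q_k:=\frac{3D^4}{((k-R)^2+D^2)((k-R)^2+4D^2)}.
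\]
Negative terms occur only at corners. Those in $[R/2,\infty)$ have $\nu_k\ge-\varepsilon$, and add up to $O(\varepsilon\varrho D)$ because $Q\le D\mathcal P_{R+iD}$. The others add up to $O(D^4/R^3)=O(\varrho^3D)$. Hence $\sum_k|\nu_k|Q_k\lesssim(\varepsilon+\varrho^2)\varrho D$. As $\varrho D=\La^9$ and $Q_k\gtrsim1$ for $|k-R|\le2D$, this proves the estimate.

Finally, there is a corner in $[R-2D,R+2D]$. Otherwise $\omega_\lambda$ would be affine on this interval, where $\Omega_R$ is at distance $\gtrsim\varrho D=\La^9$ from every affine function, contradicting Theorem~\ref{thm:bulk}. If $\kappa\le1$, the estimate with $\varepsilon=0$ therefore gives $1-\sqrt\kappa\lesssim n^{-1/3}\La^{15}$. Thus $\kappa\ge1-Cn^{-1/3}\La^{15}$ in all cases. The same holds for $\kappa'$, and \eqref{kappa} yields $\kappa\le1+n^{-1/4}$.
\end{proof}

If a holomorphic function $f$ maps the upper half-plane into the upper or the lower half-plane, then the Schwarz--Pick lemma gives
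\begin{equation}\label{pick}
 |f'(z)|\le|\Im f(z)|/\Im z.
\end{equation}
In particular, $v|f(t+iv)|$ is non-decreasing in $v$. This applies to $m$, $g-1$ and $1/g-1$.

\begin{lem}[Riccati equation]\label{lem:riccati}
We have $\sigma=o(n^{-1/6})$. The function $M_n(\xi):=n^{1/6}m(R+n^{1/6}\xi)$ satisfies
\[
 M_n'(\xi)+M_n(\xi)^2=\xi+O(1/\La)\quad\text{for }|\xi|\le\La^6/2,\ \Im\xi\ge1/\La.
\]
\end{lem}

\begin{proof}
The rational function
\[
 \mathcal N:=g+\frac1g+\frac{g'}g-\frac z{\sqrt n}
\]
has at most simple poles at the corners, with residues $\tilde p_x-1$ and $1-\tilde c_y$. Let $\mathcal N_0$ be obtained by subtracting the principal parts at the corners within $2D$ of $R$. By Lemma~\ref{lem:residues},
\begin{equation}\label{N0}
 |\mathcal N-\mathcal N_0|\lesssim n^{-1/4}\La^{15}/|\Im z|.
\end{equation}
Put $\mathcal E:=\varrho\La^2/D=n^{-1/3}/\La$. We claim that
\begin{equation}\label{claim}
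 |\mathcal N_0-\sigma^2-2\sigma m_0|\lesssim\mathcal E\,D^2/|\Im z|^2\quad\text{for non-real $z$ with }|z-R|\le D.
\end{equation}
By \eqref{N0} and symmetry, it suffices to prove this for $\mathcal N$ and $v=\Im z>0$. Let $v_1:=\La^2/\varrho=n^{1/6}/\La$. If $v\ge v_1$, then $|m|\lesssim\varrho$ by \eqref{match}, and $|m'|\lesssim\varrho/v$ by \eqref{pick}. Hence
\[
 \mathcal N=2\cosh m-2\cosh m_0+m'=\sigma^2+2\sigma m_0+O(\varrho\La^2/v+\varrho^4),
\]
which is sufficient. If $v<v_1$, comparison with the height $v_1$ shows that $m$, $g-1$ and $1/g-1$ are $O(\La^2/v)$. Then
\[
 \mathcal N=-(g-1)(1/g-1)+m'-(z-R)/\sqrt n=O(\La^4/v^2).
\]
Also $\sigma^2+2\sigma m_0=O(\varrho^2)=O(\La^4/v^2)$. Since $\mathcal ED^2=\La^{11}$, this proves \eqref{claim}.

On the circle $|z-R|=D$, the polynomial $\varphi(z):=(1-(z-R)^2/D^2)^2$ has modulus $4|\Im z|^2/D^2$. As $\mathcal N_0$ is holomorphic in the closed disc, \eqref{claim} and Cauchy's theorem give $|\sigma\oint\varphi m_0\,dz|\lesssim\mathcal ED$. Collapsing the contour onto the cut of $m_0$, we find
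\[
 \Big|\oint\varphi m_0\,dz\Big|=2\pi\int_{R-D}^R\varphi\rho\,dt\asymp\varrho D.
\]
Thus $|\sigma|\lesssim\mathcal E/\varrho=n^{-1/6}\La^{-4}$. Now \eqref{claim} shows that $|\varphi\mathcal N_0|\lesssim\mathcal E$ on the circle, and hence inside it. By \eqref{N0}, $\mathcal N=O(\mathcal E)$ for $|z-R|\le D/2$ and $v\ge v_1$. In this region $\mathcal N=m^2+m'-(z-R)/\sqrt n+O(\varrho^4)$, and rescaling completes the proof.
\end{proof}

\subsection{Main result: the longest rows}

\begin{thm}\label{thm:edge}
For each fixed $i\ge1$, formula \eqref{airy} holds uniformly over maximal partitions $\lambda$ of $n$.
\end{thm}

\begin{proof}
Consider any sequence of maximal partitions. We first show that $T:=(\lambda_1-R)/n^{1/6}$ is bounded above. Suppose $T\ge0$, and let $z:=\lambda_1+in^{1/6}$. The cell $[\lambda_1-1,\lambda_1]$ is occupied, so $n^{-1/6}\lesssim\theta(z)\lesssim\varrho$. Then \eqref{twosided} gives $|\Re m(z)|\lesssim n^{-1/6}$. By \eqref{match} and $|\Im m_0(z)|\lesssim n^{-1/6}$, we deduce that $|m_0(z)|\lesssim\La^2n^{-1/6}$, and hence $T\lesssim\La^4$. Lemma~\ref{lem:riccati} therefore applies at $\xi=T+i$. Taking real parts and using \eqref{pick}, we obtain
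\[
 T\le(\Re M_n)^2-(\Im M_n)^2+|\Im M_n|+1\lesssim1.
\]

Next, Lemma~\ref{lem:riccati} and \eqref{pick} give $|M_n|^2\le|\xi|+1+|M_n|/\Im\xi$ on any compact subset of the upper half-plane, for large $n$. So $(M_n)$ is a normal family. Every limit point $M$ satisfies $M'+M^2=\xi$ and $\Im M\le0$. Thus $M=f'/f$ for a non-zero solution of $f''=\xi f$. If $f$ were not a multiple of $\Ai$, we would have $f'/f\sim\sqrt\xi$ as $\xi\to\infty$ along the ray $\arg\xi=\pi/4$, contradicting $\Im M\le0$. Hence $M_n\to\Ai'/\Ai$ locally uniformly.

Locally uniform convergence of Herglotz functions implies vague convergence of their representing measures. The measure of $-\Ai'/\Ai$ is $\sum_j\delta_{\mathfrak a_j}$. By \eqref{theta}, the measure of $-M_n$ is a sum of unit masses, spread over intervals of length $n^{-1/6}$ at the points $(\lambda_j-j-R)/n^{1/6}$. These points decrease with $j$ and are bounded above. The $j$th of them therefore converges to $\mathfrak a_j$, which is \eqref{airy}.
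\end{proof}

\end{document}
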